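\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Alt}{Alt}
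\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Resonances for symmetric spaces of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the resolvent of the Laplacian on a Riemannian symmetric space $G/K$ of noncompact type. We prove that it continues holomorphically along every path avoiding an explicit discrete set, and we find the sharp order of its singularities over all sheets. This settles the existence problem for resonances in every rank. An irreducible space has resonances exactly when $\rank G=\rank K$, or when $G$ is locally isomorphic to $SL(3,\R)$ or to $SO(q,q)$ with $q\geq3$ odd. For irreducible spaces with $\rank G=\rank K$, we also compute the residues on the first nonphysical sheet. Outside two classical families and one exceptional space, they reproduce the spectral projectors of the compact dual.
\end{abstract}

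\maketitle
\tableofcontents

\section{Introduction}

\subsection{Resonances of symmetric spaces: setting and main results}

Let $X=G/K$ be a Riemannian symmetric space of noncompact type and of rank $n$, with $G$ connected semisimple with finite centre. Let $E=\mathfrak a^*$ be the dual of a Cartan subspace. We write $\Sigma\subset E$ for the restricted roots, $m_\beta$ for their multiplicities, $W$ for the Weyl group, and $\rho=\frac12\sum_{\beta>0}m_\beta\beta$. The nonnegative Laplacian $\Delta_X$ has spectrum $[|\rho|^2,\infty)$, so that
\[
R(\zeta):=(\Delta_X-|\rho|^2+\zeta)^{-1}
\]
is holomorphic on $\C\setminus\R_-$. All statements about the continuation of $R$ refer to the functions $\la R(\zeta)f,g\ra=\int_X(R(\zeta)f)\,g$, with $f,g\in C_c^\infty(X)$.

The resonance problem is to continue $R$ through $\R_-$ as far as possible, to decide whether the continuation has poles, and to describe them. It has been solved in rank one and for part of the spaces of rank two, as we recall below. Here we treat all spaces.

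We denote by $\Sigma_*$ the system of roots $\beta$ such that $2\beta\notin\Sigma$, and by $\Sigma_o$ the system of roots of odd multiplicity. One has $\Sigma_o\subset\Sigma_*$. For $\beta\in\Sigma_*$ and $x\in E_\C$, set
\[
x_\beta:=\frac{\la x,\beta\ra}{\la\beta,\beta\ra},\qquad h_\beta:=\frac{m_{\beta/2}}4+\frac{m_\beta}2 .
\]
The hyperplanes $\{x_\beta=h_\beta+k\}$, with $\beta\in\Sigma_o$ and $k\in\Z$, form a locally finite family in $E$. Hence
\[
\cB:=\{0\}\cup\big\{\operatorname{dist}(0,L)^2:\ L\neq\emptyset\text{ is an intersection of such hyperplanes}\big\}
\]
is a closed discrete subset of $[0,\infty)$. The singularities are governed by one integer.

\begin{definition}\label{d:nu}
Choose a set of pairwise orthogonal roots of $\Sigma_o$ which is maximal for inclusion, and let $E_0\subset E$ be its orthogonal complement. We set
\[
\nu=\nu(X):=\dim E_0+\sharp(\Sigma\cap E_0).
\]
\end{definition}

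By Lemma~\ref{l:E0}, $\nu$ does not depend on this choice, and $\dim E_0=\rank G-\rank K$. It is additive for products. For irreducible spaces, the tables in~\cite[Ch.~X]{He78} give the following values.
\[
\begin{array}{l|c}
G&\nu\\\hline
\rank G=\rank K&0\\
SL(k,\R)&\lfloor (k-1)/2\rfloor\\
SO_0(q,q),\ q\geq3\text{ odd}&1\\
E_{6(6)}&2\\
SO_0(p,q),\ p>q\text{ both odd}&3\\
\text{all multiplicities even}&n+\sharp\Sigma
\end{array}
\]

Near a point $a$, we write $\tau=\zeta-a$ and we denote by $\cO$ the holomorphic germs at $a$. Set
\[
\F_j:=\begin{cases}\tau^{j/2-1}&\text{if $j=0$ or $j$ is odd},\\ \tau^{j/2-1}\log\tau&\text{if $j\geq2$ is even},\end{cases}
\qquad \cN_j:=\cO+\sum_{i\geq j}\cO\,\F_i=\C\,\F_j\oplus\cN_{j+1}.
\]
A \emph{branch at $a$} is a continuation along a path ending near $a$, restricted to a small slit disc centred at $a$. Finally, let $\varphi_x$, $x\in E_\C$, be the spherical functions, indexed so that $\varphi_\rho=1$. We denote by $\Pi_x:C_c^\infty(X)\to C^\infty(X)$ the convolution with $\varphi_x$.

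\begin{theorem}\label{t:continuation}
The following statements hold for every $X$.
\begin{enumerate}
\item The resolvent continues holomorphically along every path in $\C\setminus\cB$. Its branches at $0$ are bounded.
\item Every branch at a point $a\in\cB\setminus\{0\}$ belongs to $\cN_\nu$. The coefficient of $\F_\nu$ in it is a finite linear combination of operators $\Pi_v$ with $v\in E$ and $|v|^2=a$.
\end{enumerate}
\end{theorem}

We call $a>0$ a \emph{resonance} if $\tau^{-1}$ or $\tau^{-1/2}$ has a nonzero coefficient in some branch at $a$. Both terms are poles in the local parameter $\sqrt\tau$. The resonances found for $SL(3,\R)$ in~\cite{HPP17a} are of the second kind.

\begin{theorem}\label{t:existence}
If $\Sigma_o\neq\emptyset$, there are infinitely many $a\in\cB$ at which some branch of $R$ has a nonzero coefficient of $\F_\nu$. Consequently, the following are equivalent:
\begin{enumerate}
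\item $X$ has a resonance;
\item $X$ has infinitely many resonances;
\item $\nu\leq1$;
\item all irreducible factors of $X$ satisfy $\rank G=\rank K$, with at most one exception, which is the symmetric space of $SL(3,\R)$ or of $SO_0(q,q)$ with $q\geq3$ odd.
\end{enumerate}
\end{theorem}

For instance, $SL(k,\R)/SO(k)$ has resonances only for $k\leq4$. For $k=5,6$ the strongest singularities are logarithmic. For $k\geq7$ there are infinitely many branch points, and every branch is bounded at each of them. The cases $\rank G-\rank K=0$ and $1$ are also those in which $L^2$-cohomology and $L^2$-torsion, respectively, do not vanish~\cite{Ol}.

We next compute residues. The \emph{first branch} of $R$ at $a>0$ is obtained by starting in the lower half-plane, crossing $\R_-$, and approaching $a$ from the upper half-plane. Let $\mathcal R_a$ be the coefficient of $\tau^{-1}$ in this branch. Put
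\[
\Lambda:=\{\mu\in E:\ \mu_\beta\in\Z\text{ for all }\beta\in\Sigma_*\}.
\]
By the Cartan--Helgason theorem~\cite[Ch.~V]{He84}, the set $\Lambda^+$ of dominant elements of $\Lambda$ indexes the finite-dimensional irreducible spherical representations $V_\mu$. The operator $\Pi_v$ has finite rank exactly when $v\in W(\rho+\Lambda^+)$.

\begin{theorem}\label{t:residues}
Let $X$ be irreducible with $\rank G=\rank K$.
\begin{enumerate}
\item\label{i:dual} Unless $X$ is one of the spaces in \eqref{i:so} or \eqref{i:sp}, there is $C_X\neq0$ such that, for all $a>0$,
\[
\mathcal R_a=C_X\sum_{\mu\in\Lambda^+,\ |\rho+\mu|^2=a}(\dim V_\mu)\,\Pi_{\rho+\mu}.
\]
\item\label{i:so} Let $G=SO_0(p,q)$ with $p>q\geq2$ and $p+q$ odd, the roots being $\pm e_i$ and $\pm e_i\pm e_j$. Then $\mathcal R_a$ is a linear combination, with nonzero coefficients, of all the $\Pi_{\rho+\mu}$ such that $|\rho+\mu|^2=a$ and $\mu=\sum\mu_ie_i$ with integers $\mu_1\geq\dots\geq\mu_q\geq0$.
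\item\label{i:sp} If $G=Sp(2n,\R)$ with $n\geq3$, or $G=F_{4(4)}$, then $\mathcal R_a=0$ for all $a>0$.
\end{enumerate}
\end{theorem}

In case~\eqref{i:dual}, $\mathcal R_a\neq0$ exactly when $a-|\rho|^2$ is a Laplace eigenvalue of the simply connected compact dual of $X$. Up to a constant, the kernel of $\mathcal R_a$ is then the analytic continuation of the kernel of the corresponding spectral projector. In case~\eqref{i:so}, $\mu$ lies in $\Lambda^+$ only if all the $\mu_i$ have the same parity, so residues of infinite rank occur. In case~\eqref{i:sp}, terms $\tau^{-1}$ do exist by Theorem~\ref{t:existence}, but on other branches.

\medskip
In rank one, the resonances and their residues are described in~\cite{GZ,MW,HP}. In arbitrary rank, Mazzeo and Vasy~\cite{MV} continued the resolvent by complex scaling, and Strohmaier~\cite{St} by means of the Fourier transform. Their continuations do not cross the half-line $[a_0,\infty)$ of the nonphysical sheets, where $\sqrt{a_0}$ is the distance from the origin to the poles of the Plancherel density. This answers the question only when all multiplicities are even, since the density then has no poles.

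Hilgert, Pasquale and Przebinda crossed this half-line in three situations of rank two: for $SL(3,\R)$~\cite{HPP17a}, for products of two spaces of rank one~\cite{HPP17b}, and for the root systems $BC_2$ and $C_2$ except $SO_0(p,2)$ with $p$ odd~\cite{HPP16}. These articles leave the general case open. We are not aware of a later solution for the remaining spaces of rank two, or for any space of rank at least three with a root of odd multiplicity.

\subsection{Sketch of the proofs and multiplication operators}

Our starting point is the method used by Dang, Guedes Bonthonneau, L\'eautaud and Rivi\`ere for Poincar\'e series of convex bodies~\cite[Theorem~1.5 and \S4]{DGLR}. They write the resolvent of a multiplication operator as the Cauchy transform of an integral $\cJ$ over level sets, and continue $\cJ$ as a branched function. Square roots or logarithms appear at the critical values, according to the parity of the dimension. For an infinite sum of such resolvents, they analyze finitely many terms exactly and show that the rest is holomorphic on a large domain.

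The Fourier transform on $X$ turns $\Delta_X-|\rho|^2$ into multiplication by $|\lambda|^2$, and $\cJ$ is a spherical mean of the Plancherel density. One polar hyperplane of the density contributes the resolvent of multiplication by a linear function on the sphere, which is the situation of~\cite{DGLR}. Here infinitely many hyperplanes meet in high codimension. We deal with this in three steps.

First, Weyl symmetry replaces the product of cotangents over all positive roots of $\Sigma_o$ by a product over $n-\dim E_0$ independent roots. In type $A$ this is Schur's Pfaffian identity, whose three-term case underlies~\cite{HPP17a}. In general the sets of roots come from Herb's two-structures~\cite{Herb}.

Second, on a given disc, we express $\cJ$ through finitely many model functions attached to flags of affine subspaces. They solve a triangular system of first order differential equations, which controls all sheets at once. The recursion is of the kind known for the Schl\"afli function and for one-loop Feynman integrals~\cite{Ao,DD}.

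Third, we show that the leading singularities of distinct model functions cannot cancel on every sheet. The existence of resonances then follows from one nonzero iterated residue.

\subsection{Organization of the article}

Section~\ref{s:rewriting} reduces the problem to spherical means, states two technical results, and deduces Theorems~\ref{t:continuation} and~\ref{t:existence} from them. These results are proved in Sections~\ref{s:model} and~\ref{s:means}. Section~\ref{s:residues} contains the proof of Theorem~\ref{t:residues}. Appendix~\ref{a:signs} proves the combinatorial identity that we need.

\section{Rewriting the resolvent in terms of spherical means}\label{s:rewriting}

We write $\doteq$ for equality up to a nonzero constant depending only on $X$. We put $\beta^\vee=2\beta/|\beta|^2$, and we denote by $W_o$ the Weyl group of $\Sigma_o$.

\subsection{The Plancherel density}

We use three facts on multiplicities, which can be read from the tables in~\cite[Ch.~X]{He78}.
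\begin{itemize}
\item[(M1)] If $\beta$ and $\beta/2$ are roots, then $m_\beta$ is odd and $m_{\beta/2}$ is even. In particular $2h_\beta\in\Z$ for all $\beta\in\Sigma_*$.
\item[(M2)] If $\beta$ lies in an irreducible component of $\Sigma_o$ of rank at least two, then $\beta/2\notin\Sigma$. Thus $h_\beta\in\frac12+\Z$.
\item[(M3)] If $X$ is irreducible and $\emptyset\neq\Sigma_o\neq\Sigma_*$, then $\Sigma_*$ has type $B$, $C$ or $F$, and $\Sigma_o$ is its set of long roots.
\end{itemize}

\begin{lemma}\label{l:E0}
The space $E_0$ is unique up to $W_o$, and $\dim E_0=\rank G-\rank K$.
\end{lemma}

\begin{proof}
The product of the reflections in the chosen roots equals $1$ on $E_0$ and $-1$ on $E_0^\perp$. By maximality, $E_0^\perp$ contains a vector which is regular for $\Sigma_o$. So this product sends a chamber to its opposite, and is conjugate to the longest element of $W_o$. This proves uniqueness.

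Extend $\mathfrak a$ to a Cartan subalgebra. Complex conjugation permutes the roots restricting to a given $\beta$, with at most one fixed point. Hence $\Sigma_o$ is the system of real roots. A Cayley transform in a real root $\beta$ lowers the noncompact dimension by one, and the remaining real roots are those orthogonal to $\beta$. A Cartan subalgebra without real roots is maximally compact~\cite[\S VI.7]{Kn}. Applying the transforms in the chosen roots successively gives the dimension.
\end{proof}

For $f,g\in C_c^\infty(X)$, the function $\psi(x):=\la\Pi_xf,g\ra$ is entire, $W$-invariant, and rapidly decreasing on $iE$. The inversion formula~\cite[Ch.~III]{He08} gives
\begin{equation}\label{e:inversion}
\la R(\zeta)f,g\ra\doteq\int_E\frac{(\psi\Omega)(i\lambda)}{\zeta+|\lambda|^2}\,d\lambda,\qquad \Omega(x):=\frac1{\mathbf c(x)\mathbf c(-x)} .
\end{equation}
The density $\Omega$ is $W$-invariant. With $h'_\beta=\frac14m_{\beta/2}+\frac12$, the Gindikin--Karpelevich formula~\cite[Ch.~IV]{He84} reads
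\[
\mathbf c(x)\doteq\prod_{\beta\in\Sigma_*^+}\frac{2^{-2x_\beta}\,\Gamma(2x_\beta)}{\Gamma(x_\beta+h'_\beta)\,\Gamma(x_\beta+h_\beta)} .
\]
If $2h$ is a positive integer, the reflection formula gives
\[
\Gamma(h+s)\Gamma(h-s)=\frac{\pi\,Q_h(s)}{\sin\pi(h-s)},\qquad Q_h(s):=\prod_{j=1}^{2h-1}(s-h+j).
\]
Since $h_\beta-h'_\beta=(m_\beta-1)/2$, we obtain $\Omega\doteq PT$, where
\begin{equation}\label{e:PT}
P(x):=\prod_{\beta\in\Sigma_*^+}x_\beta\,Q_{h'_\beta}(x_\beta)\,Q_{h_\beta}(x_\beta),\qquad T:=\prod_{\beta\in\Sigma_o^+}t_\beta,\qquad t_\beta(x):=i\cot\pi(x_\beta-h_\beta).
\end{equation}
As $t_{-\beta}=-t_\beta$, both $T$ and $P$ are anti-invariant under $W_o$. If $m_\beta$ is even, the factor of $P$ indexed by $\beta$ vanishes to order exactly two at $x_\beta=0$. The roots in $E_0$ belong to $\Sigma_*\setminus\Sigma_o$, by maximality and (M1). Therefore
\begin{equation}\label{e:varpi}
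P=\varpi P_0,\qquad \varpi(x):=\prod_{\beta\in\Sigma^+\cap E_0}x_\beta^2,
\end{equation}
and the polynomial $P_0$ does not vanish identically on $E_0^\perp$. We set
\[
r:=n-\dim E_0,\qquad 2d:=\deg\varpi,\qquad N:=n+2d,\qquad\text{so that}\quad\nu=N-r .
\]

\subsection{Reduction to independent roots}

For a set $S$ of roots of $\Sigma_o$, put $t_S:=\prod_{\beta\in S}t_\beta$ and, for $x\in E$, $\eps_S(x):=\prod_{\beta\in S}\sgn x_\beta$. For a function $u$, put $\Alt u:=\sum_{w\in W_o}\det(w)\,u\circ w$.

We call $S\subset\Sigma_o^+$ \emph{admissible} if its intersection with each irreducible component of $\Sigma_o$ has the following form.
\begin{itemize}
\item In types $A$, $D$, $E$ and $G_2$, it consists of pairwise orthogonal roots.
\item In types $B_k$, $C_k$ with $k\geq2$, and $F_4$ with $k=4$, there is an orthogonal basis $e_1,\dots,e_k$ of vectors of equal length such that the component contains all $e_i\pm e_j$ with $i\ne j$, and all $e_i$ (type $B$) or all $2e_i$ (types $C$, $F$). The set consists of two non-orthogonal roots in each plane $\R e_{2i-1}+\R e_{2i}$, together with the positive root in $\R e_k$ if $k$ is odd.
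\end{itemize}
An admissible set is linearly independent, and its span has an orthogonal basis of roots of $\Sigma_o$.

\begin{lemma}\label{l:reduction}
There is an admissible set $S$ such that $\Alt\eps_S\neq0$ and $\Alt t_S\doteq T$. One may take $E_0=S^\perp$, so that $\sharp S=r$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:signs}, the anti-invariant function $\eps_{\Sigma_o^+}$ is a linear combination of functions $\eps_S$ with $S$ admissible. For one of them, $\Alt\eps_S=C\eps_{\Sigma_o^+}$ on regular vectors, with $C\neq0$. No root of $\Sigma_o$ is orthogonal to this $S$, since its reflection would fix $\eps_S$ and force $C=0$. So $S^\perp$ is a possible choice of $E_0$.

We now show that
\begin{equation}\label{e:transfer}
\Alt\eps_S=C\eps_{\Sigma_o^+}\quad\Longrightarrow\quad\Alt t_S=CT .
\end{equation}
Both sides factor over the irreducible components of $\Sigma_o$, and components of rank one are trivial. In the other components, (M2) gives
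\[
t_\beta=\frac{e^{-\beta^\vee/2}-e^{\beta^\vee/2}}{e^{-\beta^\vee/2}+e^{\beta^\vee/2}},\qquad\text{where}\quad e^{\xi}(x):=e^{i\pi\la\xi,x\ra}.
\]
Let $D$ be the product of these denominators over the positive roots. It is invariant. So $D\Alt t_S$ is an anti-invariant combination of exponentials $e^\xi$ with $\xi=\frac12\sum_{\beta>0}\pm\beta^\vee$. Let $\xi_0$ be the exponent in which all signs are positive. If $\xi$ is strictly dominant, then $\xi-\xi_0$ is dominant and is minus a sum of positive coroots, hence zero. Thus $D\Alt t_S$ is a multiple of the Weyl denominator $DT$. For regular $y\in E$, one has $t_\beta(isy)\to\sgn y_\beta$ as $s\to+\infty$, and this identifies the constant.
\end{proof}

We fix such a set $S$, and $E_0=S^\perp$, from now on.

\subsection{Decomposition according to level sets}

Put $\se_s(\zeta):=\zeta^{s-1}/\Gamma(s)$ for $s>0$. For the convolution $(u*u')(\zeta)=\int_0^\zeta u(z)u'(\zeta-z)\,dz$, one has $\se_s*\se_{s'}=\se_{s+s'}$. We write $Iu:=\se_1*u$ for the primitive vanishing at $0$.

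Let $\Delta$ be the Euclidean Laplacian $\sum\partial_j^2$, and $d\theta$ the rotation-invariant probability measure on the unit sphere of $E$. If $\Phi$ is holomorphic near $0\in E_\C$, we set, for small $\zeta>0$,
\begin{equation}\label{e:J}
\cJ_\Phi(\zeta):=\se_{n/2}(\zeta)\int\Phi(\sqrt\zeta\,\theta)\,d\theta=\sum_{j\geq0}\gamma_j(\Phi)\,\se_{n/2+j}(\zeta),\qquad\gamma_j(\Phi):=\frac{\Delta^j\Phi(0)}{4^jj!}.
\end{equation}
The second equality is Pizzetti's formula. If $\Phi$ is meromorphic on $E_\C$ with poles on real hyperplanes missing $0$, the mean in~\eqref{e:J} is holomorphic for $\zeta\notin(0,\infty)$. The resulting continuation of $\cJ_\Phi$ to the upper half-plane is called its \emph{first branch}.

\begin{lemma}\label{l:cauchy}
Let $\cJ:=\cJ_{\psi\Omega}$. Then $\cJ\doteq\cJ_{\psi Pt_S}$. When $\zeta$ crosses $(-\infty,0)$, the continuation of $\la R(\zeta)f,g\ra$ is its original value plus a fixed nonzero multiple of $\cJ$. For an upward crossing, the added term is a multiple of the first branch of $\cJ$.
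\end{lemma}

\begin{proof}
Spherical means are invariant under $W_o$, and $\sum_{w\in W_o}(\psi Pt_S)\circ w=\psi P\Alt t_S\doteq\psi\Omega$. This proves the first claim. In polar coordinates, \eqref{e:inversion} becomes
\begin{equation}\label{e:cauchy}
\la R(\zeta)f,g\ra\doteq\int_{-\infty}^0\frac{\cJ(u+i0)}{\zeta-u}\,du .
\end{equation}
The density is holomorphic near $(-\infty,0)$, and the other claims follow from the residue theorem.
\end{proof}

\subsection{Main technical results}

Let $N\geq1$ be any integer and let $\ba=(a_1,\dots,a_k)$, with $0=a_0<a_1<\dots<a_k$ and $k\leq N$. We define the \emph{model functions} $Z^N_\ba\in\zeta^{N/2-1}\C[[\zeta]]$ by
\begin{equation}\label{e:Z}
Z^N_\emptyset:=\se_{N/2},\qquad\Big(\zeta-a_k-\frac{N-k}2\,I\Big)Z^N_{(a_1,\dots,a_k)}=\sqrt{a_k-a_{k-1}}\;Z^N_{(a_1,\dots,a_{k-1})}.
\end{equation}
The operator on the left is invertible on formal series because $a_k\neq0$.

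\begin{proposition}[Model functions]\label{p:model}
Let $1\leq k\leq N$.
\begin{enumerate}
\item\label{i:local} The series $Z^N_\ba$ converges near $0$ and continues along every path avoiding $0,a_1,\dots,a_k$. Its branches lie in $\cO+\zeta^{N/2-1}\cO$ at $0$, in $\cN_{N-i}$ at $a_i$, and in $\cO+\C\,\F_{N-k}$ at $a_k$.
\item\label{i:indep} Let $Z$ be a linear combination, with coefficients not all zero, of functions $Z^N_\ba$ indexed by distinct sequences of length $k$ with the same last entry $a$. Then some branch of $Z$ at $a$ has a nonzero coefficient of $\F_{N-k}$.
\end{enumerate}
\end{proposition}

A \emph{flag} $\bL$ of length $k$ is a chain of affine subspaces $E=L_0\supset L_1\supset\dots\supset L_k$, with $\dim L_i=n-i$, such that the numbers $a_i=\operatorname{dist}(0,L_i)^2$ increase strictly. Its \emph{type} is $\ba(\bL)=(a_1,\dots,a_k)$. Let $c_i$ be the point of $L_i$ nearest to $0$, and call $c(\bL):=c_k$ the \emph{centre} of $\bL$. The vector
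\[
n_i:=\frac{c_i-c_{i-1}}{\sqrt{a_i-a_{i-1}}}
\]
is a unit normal to $L_i$ in $L_{i-1}$. To a meromorphic function $\phi$ on the complexification of $L_{i-1}$, we associate the function $y\mapsto\Res_{s=0}\phi(y+sn_i)$ on that of $L_i$. We denote by $\res_\bL$ the composition of these $k$ operations.

\begin{proposition}[Spherical means]\label{p:means}
Let $\alpha_1,\dots,\alpha_r\in E$ be linearly independent. Let $\Phi_0$ be meromorphic on $E_\C$, with at most simple poles along a locally finite family of hyperplanes $\{\la\alpha_j,x\ra=s\}$, $s\in\R\setminus\{0\}$. Let $\Phi=\varpi\Phi_0$, where $\varpi$ is a homogeneous polynomial of degree $2d$ depending only on the component of $x$ orthogonal to all the $\alpha_j$. Put $N=n+2d$.

Then $\cJ_\Phi$ continues along every path avoiding $0$ and the squared distances from $0$ to the intersections of these hyperplanes. Its branches at $0$ are bounded if $N\geq2$. Each branch at $a>0$ lies in $\cN_{N-r}$, and agrees modulo $\cN_{N-r+1}$ with the continuation along the same path of
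\begin{equation}\label{e:leading}
\frac1{4^dd!}\sum_{\bL}q_\bL(\Phi)\,Z^N_{\ba(\bL)},\qquad q_\bL(\Phi):=\big(\Delta_{L_r}^d\res_\bL\Phi\big)(c(\bL)).
\end{equation}
The sum runs over the flags of length $r$ with $|c(\bL)|^2=a$, and has finitely many nonzero terms.
\end{proposition}

\subsection{End of the proof of Theorems~\ref{t:continuation} and~\ref{t:existence}}

\begin{proof}[Proof of Theorem~\ref{t:continuation}]
By~\eqref{e:varpi}, Proposition~\ref{p:means} applies to $\Phi=\psi Pt_S$. Indeed, a pole of $t_\beta$ along $\{x_\beta=0\}$ is cancelled by the factor $x_\beta$ of $P_0$. Hence $\cJ$ continues along every path in $\C\setminus\cB$. By Lemma~\ref{l:cauchy}, so does $\la Rf,g\ra$, and each continuation is the original function plus a linear combination of continuations of $\cJ$. The original function is holomorphic near $(0,\infty)$. Thus all branches at $a>0$ lie in $\cN_\nu$.

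We compute the leading coefficient. For a flag of length $r$ and $w\in W_o$, the residue $\res_\bL(t_S\circ w)$ is a constant. It vanishes unless $L_r=c(\bL)+w^{-1}E_0$. In that case the restriction of $P$ to $L_r$ vanishes to order at least $2d$ at $c(\bL)$. Therefore
\[
q_\bL\big(\psi P\,(t_S\circ w)\big)=\psi(c(\bL))\,q_\bL\big(P\,(t_S\circ w)\big).
\]
The group $W_o$ permutes the flags of a given type $\ba$. Averaging over it and using Lemma~\ref{l:reduction}, we find
\begin{equation}\label{e:A}
\sum_{\ba(\bL)=\ba}q_\bL(\Phi)\doteq\la\mathcal A_\ba f,g\ra,\qquad\mathcal A_\ba:=\sum_{\ba(\bL)=\ba}q_\bL(\Omega)\,\Pi_{c(\bL)} .
\end{equation}
With~\eqref{e:leading}, this proves the second statement.

It remains to consider $\zeta=0$. Since $\Omega(0)=0$, the density in~\eqref{e:cauchy} is H\"older continuous up to $0$ and vanishes there. Its Cauchy transform is therefore bounded near $0$. The branches of $\cJ$ at $0$ are bounded if $N\geq2$. If $N=1$, then $n=1$ and $\cJ\doteq\zeta^{-1/2}(\psi\Omega)(\sqrt\zeta)$, which is bounded there too.
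\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:existence}]
Assume that $\Sigma_o\neq\emptyset$. By Lemma~\ref{l:cauchy}, each branch of $\cJ$ is a multiple of the difference of two branches of $\la Rf,g\ra$. In view of~\eqref{e:leading}, \eqref{e:A} and Proposition~\ref{p:model}\eqref{i:indep}, it suffices to find types $\ba$ with $\mathcal A_\ba\neq0$ and $a_r$ arbitrarily large.

Let $\beta\in\Sigma_o$ have minimal length in its irreducible component. The reflection $s_\beta$ pairs up the roots $\pm\gamma$ of $\Sigma_o$ which are neither parallel nor orthogonal to $\beta$. For these roots $\la\beta,\gamma^\vee\ra=\pm1$, so $x_{s_\beta\gamma}=x_\gamma\mp x_\beta$. By (M2), $t_\gamma t_{s_\beta\gamma}=1$ on each hyperplane where $x_\beta\in h_\beta+\Z$. Hence the residue of $T$ along such a hyperplane is a nonzero constant times $\prod_{\gamma\in\Sigma_o^+\cap\beta^\perp}t_\gamma$.

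We repeat this in $\Sigma_o\cap\beta^\perp$, and so on. This produces a maximal orthogonal set $\beta_1,\dots,\beta_r$. By Lemma~\ref{l:E0}, we may assume that it spans $E_0^\perp$. Let $E_i$ be the span of $\beta_1,\dots,\beta_i$, for $1\le i\le r$. Let $v\in E_r$ satisfy $v_{\beta_i}\in(h_{\beta_i}+\Z)\setminus\{0\}$ for all $i$. Then $L_i=v+E_i^\perp$ defines a flag $\bL$ with centre $v$, and $\res_\bL T$ is a nonzero constant. Thus
\[
q_\bL(\Omega)\doteq(\res_\bL T)\,P_0(v)\,\Delta^d\varpi .
\]
Here $\Delta^d\varpi>0$ by~\eqref{e:J}, since $\varpi$ is nonnegative on $E$ and nonzero.

We now take $v$ outside finitely many proper algebraic subsets of $E_r$, so that:
\begin{itemize}
\item $P_0(v)\neq0$;
\item $E_r$ is the only $r$-dimensional subspace spanned by roots that contains $v$;
\item the projections of $v$ onto distinct subspaces of $E_r$ spanned by roots have distinct lengths.
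\end{itemize}
A lattice coset is Zariski dense, so there are infinitely many such $v$.

Let $\bL'$ be a flag with centre $v$, with the same type $\ba$ as $\bL$, and with $q_{\bL'}(\Omega)\neq0$. Then $L'_i=v+(E'_i)^\perp$, where $E'_i$ is spanned by roots, and $a_i$ is the squared length of the projection of $v$ onto $E_i'$. The last two conditions force $\bL'=\bL$. Since $\Omega$ is $W$-invariant, the total coefficient of $\Pi_v$ in $\mathcal A_\ba$ is $\sharp(Wv)\,q_\bL(\Omega)\neq0$. Spherical functions indexed by distinct $W$-orbits are linearly independent, so $\mathcal A_\ba\neq0$.

This proves the first assertion. If $\Sigma_o=\emptyset$, then $\nu\geq3$. The equivalences now follow from Theorem~\ref{t:continuation} and from the table.
\end{proof}

\section{Analyzing the model functions and proof of Proposition~\ref{p:model}}\label{s:model}

\subsection{Local form of the branches}

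Put $U_k:=IZ^N_{(a_1,\dots,a_k)}$. Then $U_0=\se_{N/2+1}$, and~\eqref{e:Z} becomes
\begin{equation}\label{e:ODE}
(\zeta-a_k)\,U_k'-\frac{N-k}2\,U_k=\sqrt{a_k-a_{k-1}}\;U_{k-1}' .
\end{equation}
Near any point other than $a_k$, variation of constants and an integration by parts give
\begin{equation}\label{e:variation}
U_k=u_1U_{k-1}+u_2\int u_3U_{k-1},
\end{equation}
with $u_1,u_2,u_3$ holomorphic and some choice of primitive. By induction, the solution vanishing at $0$ lies in $\zeta^{N/2}\cO$, so the formal series converges. It continues along all paths avoiding $0,a_1,\dots,a_k$, and all its branches at $0$ lie in $\cO+\zeta^{N/2}\cO$.

At $a_k$, every branch of the right side of~\eqref{e:ODE} is holomorphic, because $a_k>a_{k-1}$. Solving term by term in powers of $\tau$ gives $U_k\in\cO+\C\,\F_{N-k+2}$. For $j\geq2$, the space $\cO+\cO\,\F_j$ is stable under primitives and under multiplication by $\cO$. So~\eqref{e:variation} yields
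\begin{equation}\label{e:Ulocal}
U_k\in\cO+\cO\,\F_{N-i+2}\quad\text{at }a_i,\qquad1\leq i\leq k,
\end{equation}
for every branch. Differentiating proves Item~\eqref{i:local}.

\subsection{Independence of the leading singularities}

We prove Item~\eqref{i:indep} by induction on $k$. Since $\zeta\se_s=s\,\se_{s+1}$, equation~\eqref{e:Z} gives
\begin{equation}\label{e:Z1}
Z^N_{(a)}=-\sum_{j\geq0}\frac{\Gamma(j+\frac12)}{\Gamma(\frac12)}\,a^{-j-\frac12}\,\se_{N/2+j}.
\end{equation}
The radius of convergence is exactly $a$, and $a$ is the only possible singularity on the circle of convergence. Hence the coefficient of $\F_{N-1}$ at $a$ is nonzero on the branch reached along $(0,a)$. This settles the case $k=1$.

Let $k\geq2$, so that $N\geq2$. Let $b$ be the smallest first entry among the sequences occurring in $Z$. Denote by $\operatorname{var}$ the increment of a function, continued along $(0,b)$, after one turn around $b$. It annihilates the terms with $a_1>b$.

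Suppose that $a_1=b$. By~\eqref{e:Ulocal}, $\operatorname{var}U_i\in(\zeta-b)^{(N-1)/2}\cO$ for $1\le i\le k$, whatever the parity of $N$. By the case $k=1$,
\[
\operatorname{var}U_1=C\,\se_{(N+1)/2}(\zeta-b),
\]
where $C\neq0$ depends only on $N$ and $b$. For $i\geq2$, the functions $\operatorname{var}U_i$ vanish at $b$ and satisfy~\eqref{e:ODE}. After translation by $b$, these are the equations that define the model functions with parameter $N-1$. By uniqueness,
\[
\operatorname{var}Z^N_{(b,a_2,\dots,a_k)}(\zeta)=C\,Z^{N-1}_{(a_2-b,\dots,a_k-b)}(\zeta-b).
\]
The shortened sequences are distinct, and they all end with $a-b$. By induction, some branch of $\operatorname{var}Z$ at $a$ has a nonzero coefficient of $\F_{(N-1)-(k-1)}=\F_{N-k}$. We may perturb the corresponding path so that it avoids all the singular points of $Z$. This branch is then the difference of two branches of $Z$, and one of these has the required property. \qed

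\section{Analyzing the spherical means and proof of Proposition~\ref{p:means}}\label{s:means}

In this section, $\sigma$ denotes a set of affine forms $\ell=\la\alpha_j,\cdot\ra-s$ defining hyperplanes of the given family, with at most one form for each $j$. We write $L_\sigma$ for their common zero set and $\pi_\sigma$ for the orthogonal projection onto $L_\sigma$, extended to $E_\C$. We put
\[
c_\sigma:=\pi_\sigma(0),\qquad a_\sigma:=|c_\sigma|^2,\qquad\phi_\sigma:=\prod_{\ell\in\sigma}\ell^{-1},\qquad Y^N_\sigma:=\sum_{j\geq0}\gamma_j(\phi_\sigma)\,\se_{N/2+j}.
\]

\subsection{Simple fractions}

\begin{lemma}\label{l:flags}
If $\sharp\sigma\leq N$, then $Y^N_\sigma=\sum_\bL(\res_\bL\phi_\sigma)\,Z^N_{\ba(\bL)}$, where $\bL$ runs over the flags ending with $L_\sigma$.
\end{lemma}

\begin{proof}
We argue by induction on $k=\sharp\sigma$, the case $k=0$ being trivial. Let $\alpha_\ell$ be the gradient of $\ell$, and write $c=c_\sigma=\sum_{\ell\in\sigma}\mu_\ell\alpha_\ell$. Since $\ell(x)=\la\alpha_\ell,x-c\ra$, we have
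\[
\la c,x\ra=a_\sigma+\sum_\ell\mu_\ell\,\ell(x),\qquad \la c,\nabla\phi_\sigma\ra=\la x,\nabla\phi_\sigma\ra+k\phi_\sigma .
\]
For any germ $\phi$, and with $\gamma_{-1}=0$,
\[
\gamma_j(\la x,\nabla\phi\ra)=2j\,\gamma_j(\phi),\qquad\gamma_j(\la c,x\ra\phi)=\tfrac12\gamma_{j-1}(\la c,\nabla\phi\ra).
\]
Combining these four identities gives
\[
a_\sigma\gamma_j(\phi_\sigma)+\sum_\ell\mu_\ell\,\gamma_j(\phi_{\sigma\setminus\ell})=\Big(j-1+\frac k2\Big)\gamma_{j-1}(\phi_\sigma),
\]
which means that
\begin{equation}\label{e:Yrec}
\Big(\zeta-a_\sigma-\frac{N-k}2\,I\Big)Y^N_\sigma=\sum_\ell\mu_\ell\,Y^N_{\sigma\setminus\ell}.
\end{equation}

The vector $c_\sigma-c_{\sigma\setminus\ell}$ is $\mu_\ell$ times the component of $\alpha_\ell$ parallel to $L_{\sigma\setminus\ell}$. So $\mu_\ell\neq0$ exactly when $a_\sigma>a_{\sigma\setminus\ell}$. In that case, each flag $\bL'$ ending with $L_{\sigma\setminus\ell}$ extends to a flag $\bL$ ending with $L_\sigma$, and
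\[
\mu_\ell\la\alpha_\ell,n_k\ra=\sqrt{a_\sigma-a_{\sigma\setminus\ell}},\qquad\res_\bL\phi_\sigma=\frac{\res_{\bL'}\phi_{\sigma\setminus\ell}}{\la\alpha_\ell,n_k\ra}.
\]
Every flag ending with $L_\sigma$ along which $\phi_\sigma$ has a nonzero residue arises in this way. Inserting the induction hypothesis in~\eqref{e:Yrec} and comparing with~\eqref{e:Z} proves the lemma.
\end{proof}

\subsection{Separating finitely many poles}

Fix $M>0$. We say that $\sigma$ is \emph{low} if $a_\sigma\leq(\sharp\sigma)M^2$. There are finitely many low sets, and $\emptyset$ is one of them. Let $B_\sigma$ be the open Hermitian ball of centre $c_\sigma$ and radius $M$ in the complexification of $L_\sigma$.

\begin{lemma}\label{l:low}
There are holomorphic functions $A_\sigma$ on $B_\sigma$ such that
\[
\Phi_0=\sum_{\sigma\ \mathrm{low}}(A_\sigma\circ\pi_\sigma)\,\phi_\sigma\quad\text{on }B_\emptyset .
\]
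If $\sharp\sigma=r$, then $A_\sigma$ is the restriction of $\Phi_0/\phi_\sigma$ to $B_\sigma$.
\end{lemma}

\begin{proof}
If $\sigma\subset\sigma'$, then $\pi_{\sigma'}(c_\sigma)=c_{\sigma'}$, so $\pi_{\sigma'}(B_\sigma)\subset B_{\sigma'}$. For low $\sigma$, we may thus define on $B_\sigma$, by descending induction on $\sharp\sigma$,
\begin{equation}\label{e:Asigma}
A_\sigma:=\frac{\Phi_0}{\phi_\sigma}\Big|_{B_\sigma}-\sum_{\sigma'\supsetneq\sigma,\ \sigma'\ \mathrm{low}}(A_{\sigma'}\circ\pi_{\sigma'})\,\phi_{\sigma'\setminus\sigma}.
\end{equation}
Assume that the $A_{\sigma'}$ are holomorphic. Then $A_\sigma$ has at most simple poles, along the hyperplanes $L_{\sigma\cup\ell}$. These are distinct because the $\alpha_j$ are independent. If one of them meets $B_\sigma$, then $a_{\sigma\cup\ell}<a_\sigma+M^2$, so $\sigma\cup\ell$ is low. The restriction of $\ell A_\sigma$ to it then vanishes, by~\eqref{e:Asigma} for $\sigma\cup\ell$. Hence $A_\sigma$ is holomorphic. The case $\sigma=\emptyset$ of~\eqref{e:Asigma} is the required decomposition.
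\end{proof}

\subsection{Proof of Proposition~\ref{p:means}}

If $\phi$ and $\phi'$ depend on mutually orthogonal variables, the binomial formula gives
\begin{equation}\label{e:product}
\gamma_j(\phi\phi')=\sum_{i=0}^j\gamma_i(\phi)\,\gamma_{j-i}(\phi').
\end{equation}
This applies to $\phi_\sigma$ and $\widetilde A_\sigma:=\varpi\cdot(A_\sigma\circ\pi_\sigma)$. The latter is holomorphic on $B_\emptyset$ and vanishes to order at least $2d$ at $0$. By Lemma~\ref{l:low},
\begin{equation}\label{e:Jdecomp}
\cJ_\Phi=\sum_{\sigma\ \mathrm{low}}\Big(\gamma_d(\widetilde A_\sigma)\,Y^N_\sigma+\mathsf g_\sigma*Y^N_\sigma\Big),\qquad\mathsf g_\sigma:=\sum_{j\geq1}\gamma_{d+j}(\widetilde A_\sigma)\,\se_j .
\end{equation}
The series~\eqref{e:J} for $\widetilde A_\sigma$ converges for $|\zeta|<M^2$. The Taylor coefficients of $\mathsf g_\sigma$ differ from its coefficients by a shift and by factors of polynomial growth. So $\mathsf g_\sigma$ is holomorphic for $|\zeta|<M^2$.

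Consider a path in the disc $\{|\zeta|<M^2/2\}$ that avoids the excluded points. By Lemma~\ref{l:flags} and Proposition~\ref{p:model}, $Y^N_\sigma$ continues along it. So does $\mathsf g_\sigma*Y^N_\sigma$: it is enough to integrate $\mathsf g_\sigma(\zeta-z)Y^N_\sigma(z)$ along the path itself, since $|\zeta-z|<M^2$. Termwise integration near a point $a>0$ shows that this convolution sends $\cN_j$ into $\cN_{j+2}$. It also preserves boundedness at $0$, and the branches of $Y^N_\sigma$ are bounded there if $N\geq2$.

At $a>0$, every branch of $Y^N_\sigma$ lies in $\cN_{N-r}$. It lies in $\cN_{N-r+1}$ unless $\sharp\sigma=r$ and $a_\sigma=a$. If $a<M^2/2$, all the sets $\sigma$ with these two properties are low. For a flag $\bL$ ending with such an $L_\sigma$, the last assertion of Lemma~\ref{l:low} gives
\[
\gamma_d(\widetilde A_\sigma)\,\res_\bL\phi_\sigma=\frac{q_\bL(\Phi)}{4^dd!}.
\]
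So~\eqref{e:Jdecomp} reduces to~\eqref{e:leading} modulo $\cN_{N-r+1}$. Since $M$ is arbitrary, the proposition follows. \qed

\section{Analyzing the first branch and proof of Theorem~\ref{t:residues}}\label{s:residues}

We now assume that $X$ is irreducible and that $\rank G=\rank K$. Then $S$ is a basis of $E$, $d=0$ and $N=r=n$.

\subsection{A weight on the vertices}

For a set $S'$ of independent roots of $\Sigma_o$, let $\Gamma_{S'}$ be the set of $v$ in the span of $S'$ such that $v_\beta\in h_\beta+\Z$ for all $\beta\in S'$. Suppose that $v\in\Gamma_{S'}$ and that none of these $v_\beta$ vanishes. Form the function~\eqref{e:J} associated with $\prod_{\beta\in S'}(x_\beta-v_\beta)^{-1}$, in the span of $S'$. By Lemma~\ref{l:flags} and Proposition~\ref{p:model}, it has at most a simple pole at $|v|^2$, and its other singular points lie in $[0,|v|^2)$. We denote by $\omega_{S'}(v)$ the residue of its first branch at $|v|^2$. For all other $v$, we set $\omega_{S'}(v)=0$.

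Let $\psi$ be any entire function. By~\eqref{e:Jdecomp}, the coefficient of $\tau^{-1}$ in the first branch of $\cJ_{\psi Pt_S}$ at $a$ is $(i/\pi)^n\sum_{|v|^2=a}\omega_S(v)P(v)\psi(v)$. By Lemma~\ref{l:reduction}, the same holds for $\cJ_{\psi\Omega}$, up to a constant, with $\omega_S$ replaced by
\[
\kappa:=\Alt\omega_S .
\]
As $\cJ_{\psi\Omega}$ does not change when $\psi$ is replaced by $\psi\circ w$ with $w\in W$, the function $\kappa P$ is $W$-invariant. It vanishes on the walls. Lemma~\ref{l:cauchy} therefore gives
\begin{equation}\label{e:Ra}
\mathcal R_a\doteq\sum_{v\text{ strictly dominant},\ |v|^2=a}\kappa(v)P(v)\,\Pi_v .
\end{equation}

\begin{lemma}\label{l:weights}
The weights have the following properties.
\begin{enumerate}
\item If $S_1\perp S_2$, then $\omega_{S_1\cup S_2}(v_1+v_2)=-2\pi i\,\omega_{S_1}(v_1)\,\omega_{S_2}(v_2)$ for $v_j$ in the span of $S_j$.
\item On $\Gamma_{\{\beta\}}$, one has $\omega_{\{\beta\}}(v)\doteq\sgn v_\beta$.
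\item Let $S'\subset S$ be a pair of non-orthogonal roots. They generate a system of type $B_2$. Take coordinates $(s_1,s_2)$ in its plane such that the forms $x_\beta$ are $\pm s_1,\pm s_2,\pm s_1\pm s_2$. Then the antisymmetrization of $\omega_{S'}$ under the Weyl group of this system is supported in $(\frac12\Z)^2$, where it is a nonzero multiple of
\begin{equation}\label{e:B2}
(\cos2\pi s_2-\cos2\pi s_1)\,\sgn(s_1s_2).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Y_1,Y_2$ be the functions defining the two weights, and let $b_j=|v_j|^2$. By~\eqref{e:product}, we must compute the residue of
\[
\int_0^\zeta Y_1(z)Y_2(\zeta-z)\,dz
\]
as $\zeta\to b_1+b_2$ from the upper half-plane. For small $\delta>0$, the first branch of $Y_j$ extends to $\{\Re z>b_j-2\delta\}$, with $b_j$ as its only possible pole. Replace the segment $[0,\zeta]$ by a path that runs above the real axis from $0$ to $b_1-\delta$, and then below it until it reaches $\zeta$. On the first part, $\Re(\zeta-z)>b_2$. On the second part, $\zeta-z$ lies in the upper half-plane. Apart from its two endpoints, where the singularities are integrable, this path stays away from the singular points of both factors. So the new integral remains bounded. The deformation crosses only the pole $z=b_1$, which contributes $-2\pi i\,\omega_{S_1}(v_1)\,Y_2(\zeta-b_1)$.

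(2) In dimension one, the function~\eqref{e:J} associated with $(x-s)^{-1}$ is $s(\pi\zeta)^{-1/2}(\zeta-s^2)^{-1}$. Its residue is $\pi^{-1/2}\sgn s$.

(3) By~\eqref{e:Z1} and~\eqref{e:Z},
\[
Z^2_{(a_1,a_2)}=-\frac{\sqrt{a_2-a_1}}{(\zeta-a_2)\sqrt{a_1-\zeta}} .
\]
The residue of its first branch at $a_2$ is $-i$, for all $a_1<a_2$. By Lemma~\ref{l:flags}, $\omega_{S'}(v)\doteq\sum_{c(\bL)=v}\res_\bL t_{S'}$. The antisymmetrization of $\eps_{S'}$ is nonzero, since $\Alt\eps_S\neq0$. By~\eqref{e:transfer} in type $B_2$, antisymmetrizing therefore replaces $t_{S'}$ by a nonzero multiple of
\[
T_2:=\tan\pi s_1\,\tan\pi s_2\,\tan\pi(s_1+s_2)\,\tan\pi(s_1-s_2).
\]
Polar lines of $T_2$ meet only at points $v\in(\frac12\Z)^2\setminus\Z^2$. Put $y=s-v$. If $v_1,v_2\notin\Z$, then $T_2$ is a unit times $(y_1^2-y_2^2)/(y_1y_2)$, and its iterated residues at $v$ vanish. If $v_1\notin\Z$ and $v_2\in\Z$, then
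\[
\pi^2T_2=-\frac{y_2}{y_1(y_1+y_2)(y_1-y_2)}\,\big(1+O(y)\big).
\]
Up to a common factor, the flags through the lines $y_1=0$, $y_1+y_2=0$ and $y_1-y_2=0$ contribute respectively
\[
\sgn(v_1v_2),\qquad\tfrac12\sgn(v_1^2-v_2^2),\qquad-\tfrac12\sgn(v_1^2-v_2^2).
\]
Their sum is $\sgn(v_1v_2)$. Exchanging the coordinates changes the sign of $T_2$, and~\eqref{e:B2} follows.
\end{proof}

By (M3) and the tables, $\Sigma_o$ has a component of type $B$, $C$ or $F$ exactly for the spaces in Items~\eqref{i:so} and~\eqref{i:sp} of Theorem~\ref{t:residues}. Note that $Sp(4,\R)$ is locally isomorphic to $SO_0(3,2)$.

\subsection{Proof of Item~\eqref{i:dual}}

Here $S$ is orthogonal, and Lemma~\ref{l:weights} gives
\begin{equation}\label{e:kappa}
\kappa\doteq\sum_{w\in W_o}\det(w)\,\eps_{wS}\,\mathbf 1_{\Gamma_{wS}} .
\end{equation}
Each $\Gamma_{wS}$ is a union of the same finite number of cosets of $\Lambda$. So, in the open dominant chamber, $\kappa(v)$ depends only on $v+\Lambda$. Its sum over all cosets is a nonzero multiple of the value of $\Alt\eps_S$ in this chamber, and hence is nonzero. We claim that only the coset $\rho+\Lambda$ contributes.

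Let $v$ be strictly dominant with $\kappa(v)\neq0$, and let $\alpha$ be a simple root of $\Sigma_*$. Since $\rho_\alpha=h_\alpha$, we must show that $v_\alpha\in h_\alpha+\Z$. Choose $S'=wS$ with $v\in\Gamma_{S'}$. We may assume that $\pm\alpha\notin S'$. As $S'$ is an orthogonal basis,
\[
2v_\alpha=\sum_{\beta\in S'}\la\beta,\alpha^\vee\ra\,v_\beta,\qquad\sum_{\beta\in S'}\la\beta,\alpha^\vee\ra\la\alpha,\beta^\vee\ra=4 .
\]

If $m_\alpha$ is even, then $h_\alpha\in\Z$. By (M3), exactly two of the numbers $\la\beta,\alpha^\vee\ra$ are nonzero, and they equal $\pm2$. So $v_\alpha=\pm v_\beta\pm v_{\beta'}$ with $h_\beta=h_{\beta'}$, and $v_\alpha\in\Z$.

If $m_\alpha$ is odd, the nonzero terms of the second sum equal $1$ or $3$. Their number is thus even, and (M2) gives $2v_\alpha\in\Z$ and $h_\alpha\in\frac12+\Z$. Suppose that $v_\alpha\in\Z$. Then $v-s_\alpha v=2v_\alpha\alpha\in\Lambda$, so $v$ and $s_\alpha v$ lie in the same sets $\Gamma_{wS}$. For these sets $\pm\alpha\notin wS$. As $v$ and $s_\alpha v$ are separated only by the wall of $\alpha$, we get $\eps_{wS}(s_\alpha v)=\eps_{wS}(v)$. Hence $\kappa(s_\alpha v)=\kappa(v)$, which contradicts the anti-invariance of $\kappa$. The claim follows.

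Thus, in the open dominant chamber, $\kappa$ is a nonzero constant on $\rho+\Lambda$ and vanishes elsewhere. If $v\in\rho+\Lambda$ and $0<v_\alpha<h_\alpha$ for a simple root $\alpha$, then $Q_{h_\alpha}(v_\alpha)=0$. So~\eqref{e:Ra} reduces to a sum over $\rho+\Lambda^+$.

Finally, Vretare's formula (\cite{Vr}, see also~\cite[Ch.~III, \S9]{He08}) states that
\[
\dim V_\mu=\lim_{x\to\rho}\frac{\Omega(x+\mu)}{\Omega(x)},\qquad\mu\in\Lambda^+ .
\]
The function $T$ is $\Lambda$-periodic. Moreover $P(\rho)\neq0$, because $\rho_\beta\geq h_\beta$ for all $\beta\in\Sigma_*^+$. Hence $P(\rho+\mu)=P(\rho)\dim V_\mu$, which completes the proof. \qed

\subsection{Proof of Items~\eqref{i:so} and~\eqref{i:sp}}

We use the basis $(e_i)$ from the definition of admissibility. We first antisymmetrize $\omega_S$ in each plane $\R e_{2i-1}+\R e_{2i}$, which changes $\kappa$ only by a constant. By Lemma~\ref{l:weights}, the result $\widetilde\omega$ is a product of factors~\eqref{e:B2}, with one more factor of rank one if $n$ is odd.

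In Item~\eqref{i:sp}, the roots $2e_i$ and $e_i\pm e_j$ give the forms $s_i$ and $s_i\pm s_j$. So $\widetilde\omega$ is supported in $(\frac12\Z)^n$. There it equals $\sgn(s_1\cdots s_n)$ times a function of the numbers $\cos2\pi s_i\in\{\pm1\}$. The group $W_o$ contains the permutations of the coordinates. Since $n\geq3$, two of these numbers coincide at every point, so the antisymmetrization under permutations vanishes. Thus $\kappa=0$.

In Item~\eqref{i:so}, write $v=\sum v_ie_i$. In the first plane, $s_1=(v_1+v_2)/2$ and $s_2=(v_1-v_2)/2$. The factor~\eqref{e:B2} is supported where $v_1,v_2\in\frac12+\Z$. There it equals $2\chi_1\chi_2\sgn(v_1^2-v_2^2)$, with $\chi_i:=\sin\pi v_i=\pm1$. So $\widetilde\omega$ is supported in $(\frac12+\Z)^q$ and is odd in each variable. The matrix $(\sgn(j-i))_{i,j}$ of any even size has Pfaffian $1$. Antisymmetrizing under permutations, we obtain, for $v_1>\dots>v_q>0$ in $\frac12+\Z$,
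\[
\kappa(v)\doteq\prod_{i=1}^q\chi_i\quad(q\text{ even}),\qquad\kappa(v)\doteq\sum_{k=1}^q(-1)^k\prod_{i\neq k}\chi_i\quad(q\text{ odd}).
\]
In both cases the right side is an odd integer, so it is nonzero. By~\eqref{e:PT}, $P(v)\neq0$ exactly when $v_q\geq(p-q)/2$. Since $\rho=\sum_i\big(\frac{p+q}2-i\big)e_i$, these $v$ are the vectors $\rho+\mu$ of the statement, and~\eqref{e:Ra} concludes the proof. \qed

\appendix

\section{An identity for the signs of roots}\label{a:signs}

The following lemma is a form of the sign identity for Herb's two-structures~\cite{Herb}. We include a direct proof. All identities are understood on regular vectors.

\begin{lemma}\label{l:signs}
For every reduced root system $\Psi$, the function $\eps_{\Psi^+}$ is a linear combination of functions $\eps_S$ with $S$ admissible.
\end{lemma}

\begin{proof}
Suppose first that $\Psi\neq\emptyset$ and that all its components are simply laced. For a root $\beta$, the roots $\gamma$ with $\la\gamma,\beta^\vee\ra=1$ split into pairs $\{\gamma,\beta-\gamma\}$. Let $\eta_\beta=\eta_{-\beta}$ be the product of the functions $-\eps_{\{\gamma,\beta-\gamma\}}$ over these pairs. Then
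\begin{equation}\label{e:eta}
\eta_\beta\,\eps_{\Psi^+}=\pm\,\eps_{\{\beta\}}\,\eps_{\Psi^+\cap\beta^\perp}.
\end{equation}
The sum $\sum_{\beta>0}\eta_\beta$ is invariant under the Weyl group, so it is constant. We evaluate it in the dominant chamber.

If $\beta>0$ has height $k$, then $\sum_{\gamma>0}\la\gamma,\beta^\vee\ra=2k$. So exactly $k-1$ pairs consist of two positive roots, while each other pair contains one root of each sign. Hence $\eta_\beta=(-1)^{k-1}$. The constant is therefore $N_1-N_2+N_3-\cdots$, where $N_k$ is the number of roots of height $k$. The sequence $(N_k)$ is nonincreasing~\cite{Ko}, and $N_1>N_2$ because the Dynkin diagram is a forest. So the constant is positive. Summing~\eqref{e:eta} over $\beta>0$ and arguing by induction, we express $\eps_{\Psi^+}$ through maximal sets of orthogonal roots.

It remains to treat the irreducible systems with two root lengths. In type $G_2$, and in polar coordinates, the claim is the identity
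\[
\sgn\sin6\theta=\sum_{j=0}^2\sgn\sin(2\theta+2\pi j/3).
\]

In types $B_k$, $C_k$ and $F_4$, we apply the simply laced case to the long roots and to the short roots separately, and multiply the results. In each term, and for a suitable basis, one of the two orthogonal sets is $\{e_i\}$ or $\{2e_i\}$ up to signs. For $F_4$, this uses that the three orthogonal frames of long roots are conjugate. The other set is a maximal orthogonal set in $D_k=\{\pm e_i\pm e_j\}$. After renumbering, it consists of the roots $e_{2i-1}\pm e_{2i}$, up to signs. In each plane we then apply
\[
2\sgn\big(xy(x^2-y^2)\big)=(\sgn y-\sgn x)\sgn(x+y)+(\sgn y+\sgn x)\sgn(x-y).
\]
Expanding the product gives admissible sets.
\end{proof}

\begin{thebibliography}{DGLR25}

\bibitem[Aom77]{Ao} K.~Aomoto, \emph{Analytic structure of Schl\"afli function}, Nagoya Math. J. 68 (1977), 1--16.

\bibitem[DGLR25]{DGLR} N.~V.~Dang, Y.~Guedes Bonthonneau, M.~L\'eautaud and G.~Rivi\`ere, \emph{Poincar\'e series for analytic convex bodies}, arXiv preprint, September 2025.

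\bibitem[DD98]{DD} A.~I.~Davydychev and R.~Delbourgo, \emph{A geometrical angle on Feynman integrals}, J. Math. Phys. 39 (1998), 4299--4334.

\bibitem[GZ95]{GZ} L.~Guillop\'e and M.~Zworski, \emph{Polynomial bounds on the number of resonances for some complete spaces of constant negative curvature near infinity}, Asymptotic Anal. 11 (1995), 1--22.

\bibitem[Hel78]{He78} S.~Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem[Hel84]{He84} S.~Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem[Hel08]{He08} S.~Helgason, \emph{Geometric analysis on symmetric spaces}, 2nd ed., Amer. Math. Soc., 2008.

\bibitem[Her98]{Herb} R.~A.~Herb, \emph{Discrete series characters and two-structures}, Trans. Amer. Math. Soc. 350 (1998), 3341--3369.

\bibitem[HP09]{HP} J.~Hilgert and A.~Pasquale, \emph{Resonances and residue operators for symmetric spaces of rank one}, J. Math. Pures Appl. 91 (2009), 495--507.

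\bibitem[HPP16]{HPP16} J.~Hilgert, A.~Pasquale and T.~Przebinda, \emph{Resonances for the Laplacian: the cases $BC_2$ and $C_2$ (except $SO_0(p,2)$ with $p>2$ odd)}, in Geometric methods in physics, Trends Math., Birkh\"auser, 2016, 159--182.

\bibitem[HPP17a]{HPP17a} J.~Hilgert, A.~Pasquale and T.~Przebinda, \emph{Resonances for the Laplacian on Riemannian symmetric spaces: the case of $SL(3,\R)/SO(3)$}, Represent. Theory 21 (2017), 416--457.

\bibitem[HPP17b]{HPP17b} J.~Hilgert, A.~Pasquale and T.~Przebinda, \emph{Resonances for the Laplacian on products of two rank one Riemannian symmetric spaces}, J. Funct. Anal. 272 (2017), 1477--1523.

\bibitem[Kna02]{Kn} A.~W.~Knapp, \emph{Lie groups beyond an introduction}, 2nd ed., Birkh\"auser, 2002.

\bibitem[Kos59]{Ko} B.~Kostant, \emph{The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group}, Amer. J. Math. 81 (1959), 973--1032.

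\bibitem[MV05]{MV} R.~Mazzeo and A.~Vasy, \emph{Analytic continuation of the resolvent of the Laplacian on symmetric spaces of noncompact type}, J. Funct. Anal. 228 (2005), 311--368.

\bibitem[MW00]{MW} R.~J.~Miatello and C.~E.~Will, \emph{The residues of the resolvent on Damek--Ricci spaces}, Proc. Amer. Math. Soc. 128 (2000), 1221--1229.

\bibitem[Olb02]{Ol} M.~Olbrich, \emph{$L^2$-invariants of locally symmetric spaces}, Doc. Math. 7 (2002), 219--237.

\bibitem[Str05]{St} A.~Strohmaier, \emph{Analytic continuation of resolvent kernels on noncompact symmetric spaces}, Math. Z. 250 (2005), 411--425.

\bibitem[Vre76]{Vr} L.~Vretare, \emph{Elementary spherical functions on symmetric spaces}, Math. Scand. 39 (1976), 343--358.

\end{thebibliography}

\end{document}
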